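\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[theo]{Remark}
\newtheorem{conv}{Convention}
\newtheorem{ques}{Question}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\K}{\mathbb K}
\newcommand{\Pp}{\mathbb P}
\newcommand{\Sh}{\mathbb S}
\newcommand{\sO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\fP}{\mathfrak P}
\newcommand{\fM}{\mathfrak M}
\newcommand{\bM}{\overline{\mathcal M}}
\newcommand{\qe}{\mathbf e}
\newcommand{\bd}{\mathbf d}
\newcommand{\ft}{\mathrm{ft}}
\newcommand{\st}{\mathrm{st}}

\title[Quantum Lefschetz in all genera]{Quantum Lefschetz in all genera and a splitting principle for singular fibrations}
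\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $Y\subset W$ be the zero locus of a transverse section of a nef vector bundle. We show that the quantum Lefschetz theorem holds in every genus on the factor of the twisted quantum cohomology of $W$ where the twisted pairing stays nondegenerate. No semisimplicity is assumed. The same method recovers the Gromov--Witten theory of a variety, in all genera, from that of any conic bundle, quadric bundle or fibration in Fano complete intersections over it. The total space must be smooth, but the fibers may be arbitrarily singular.
\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}

Two elementary devices move a cohomological computation from one variety to another. If $Y\subset W$ is cut out by a section of a vector bundle, one integrates over $W$ against the Euler class. If $Y\to X$ is a surjection of projective manifolds, one pulls classes back from $X$ and loses nothing. In \cite{Fan}, Fan asks how much of these two devices survives in Gromov--Witten theory. He proves a genus-$0$ version of the second for projective bundles, and his Question 1 asks for higher genus. We prove a version of each in all genera.

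In genus $0$ the first device is the quantum Lefschetz theorem \cite{KKP,CG}: the theory of $Y$ is the nonequivariant limit of a twisted theory of $W$. This is false in positive genus. The known substitutes include the genus-$1$ formula of \cite{LZ}, the localization scheme of \cite{FL}, and the logarithmic theory of \cite{CJR}, whose corrections are a new family of ``effective'' invariants. Our first theorem locates the failure. The twisted pairing degenerates in the limit, but only on some factors of the twisted quantum ring. On all the other factors, quantum Lefschetz holds in every genus with no correction.

The second device is now well understood for projective bundles. See \cite{IK} in genus $0$, and \cite{Fan2,CGT,OAI} in higher genus. For a smooth morphism one also has virtual push-forwards \cite{M2}. Singular fibers are a different matter. There is usually no torus action, and the relative obstruction theory fails to be perfect at curves in the critical locus. Genus-$0$ invariants of conic bundles are studied in \cite{CKPZ}. Our second theorem treats these and many other singular fibrations in all genera.

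Both theorems come from one construction. We multiply the equation of $Y$ by a section on the source curve that vanishes at some of the markings. With enough such markings, $H^1$ vanishes and the virtual class is an honest Euler class. Each marking costs only an insertion, which is a Seidel element, and this element is invertible exactly on the factors mentioned above.

\subsection{Statements of results}
Let $W$ be a smooth complex projective variety and $E$ a nef vector bundle on it, for instance a globally generated one. Let $\iota:Y\hookrightarrow W$ be the zero locus of a transverse section. Write $\K$ for the fraction field of the Novikov ring of $W$.

We compare two cohomological field theories (CohFTs), recalled in \eqref{eq:defY} and \eqref{eq:deftw}. The first is the Gromov--Witten theory $\Omega^Y$, with curve classes pushed forward to $W$. The second is the theory $\Omega^\lambda$ of $W$ twisted by the equivariant Euler class $e_\lambda$ of $E$. Quantum Riemann--Roch \cite{CG} computes it from the theory of $W$. Its pairing is
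\[
\eta_\lambda(a,b)=\int_W a\,b\,e_\lambda(E).
\]
Its small quantum product is regular at $\lambda=0$, and makes $H=H^*(W)\otimes\K[[\lambda]]$ a product of local rings. Let $H_+$ be the product of the local factors on which $\eta_\lambda$ is nondegenerate at $\lambda=0$. Let $H_0$ be the product of the others.

A product decomposition of the quantum ring of a CohFT $\Omega$ induces a canonical decomposition
\[
\Omega=R\,(\Omega_+\oplus\Omega_0)
\]
in all genera, where $R$ is an element of Givental's group determined in genus $0$. This is Proposition \ref{prop:split}.

\begin{theo}\label{thm:A}
The map $\iota^*$ identifies $H_+/\lambda H_+$ with a direct factor $H^Y_+$ of the quantum cohomology of $Y$. The summand $\Omega^\lambda_+$ is regular at $\lambda=0$ in every genus, and
\[
(\Omega^\lambda_+)_{g,n}(a_1,\dots,a_n)\big|_{\lambda=0}
=(\Omega^Y_+)_{g,n}(\iota^*\bar a_1,\dots,\iota^*\bar a_n)
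\quad\text{in }H^*(\bM_{g,n})\otimes\K .
\]
Here $a_i\in H_+$, and $\bar a_i$ is its value at $\lambda=0$.
\end{theo}

We will see that $H_+$ and $H_+^Y$ are the factors on which a \emph{quantum Euler class} $\qe=e_\lambda(E)+O(Q)$ is invertible.

\begin{cor}\label{cor:all}
If $\iota^*\qe|_{\lambda=0}$ is invertible in the quantum cohomology of $Y$, then $\Omega^Y=\Omega^\lambda_+|_{\lambda=0}$. In particular the theory of $W$ and the Chern classes of $E$ determine $\Omega^Y$ in all genera.
\end{cor}

\begin{rmk}
No larger factor than $H_+$ is possible, since the pairing of a CohFT must be nondegenerate. The theorem says nothing about the complementary factor of $H^*(Y)$. That factor contains the vanishing cohomology, and for a Calabi--Yau hypersurface in projective space it is everything. When $H_+$ is semisimple, Teleman's classification \cite{Tel} is also available. In general $H_+$ is not semisimple; see Remark \ref{rmk:pbdl}.
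\end{rmk}

For the second result, let $V,M_1,\dots,M_t$ be vector bundles on a smooth projective variety $X$. Let $p:W=\Pp(V)\to X$ be the bundle of lines, let $h=c_1(\sO(1))$, and put
\begin{equation}\label{eq:ci}
E=\bigoplus_j\sO(d_j)\otimes p^*M_j,\qquad d_j\ge1,\qquad
d:=\sum_j d_j\operatorname{rank}M_j<r:=\operatorname{rank}V .
\end{equation}
No positivity is required of $V$ or the $M_j$. Let $Y\subset W$ be the zero locus of a transverse section of $E$. The map $Y\to X$ need not be smooth, or even flat. Here $\Omega^Y_{g,n}$ denotes the series of push-forwards of the virtual classes of $Y$ to $\bM_{g,n}(X,\beta)$.

\begin{theo}\label{thm:B}
For every stable triple $(g,n,\beta)$ with $n\geq1$, there are integers $N,j\geq 0$, a curve class $\gamma$ on $W$ and a rational number $c\ne0$ such that
\[
\Big[\ft_*\Big(\theta\cap\Omega^Y_{g,n+N}\big(h^j,1,\dots,1,\underbrace{\qe(\psi),\dots,\qe(\psi)}_{N}\big)\Big)\Big]_{Q^\gamma}
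=c\,[\bM_{g,n}(X,\beta)]^{vir}
\]
in $H_*(\bM_{g,n}(X,\beta);\Q)$. The map $\ft$ forgets the last $N$ markings, $\theta$ is the product \eqref{eq:theta} of tautological divisor classes, and $\qe(z)$ is a universal polynomial in $h$, $z$, the Novikov variable $q$ of a line in a fiber, and the Chern classes of $V$ and the $M_j$.
\end{theo}

For a family of hypersurfaces, $\qe(z)=c_1(E)-z$ if $d\le r-2$. If $d=r-1$ one adds a constant multiple of $q$.

Tautological classes on moduli of maps to $X$ pull back to polynomials in evaluation, cotangent and boundary classes. The splitting axiom therefore gives the following.

\begin{cor}
The descendant invariants of $Y$ determine those of $X$ in all genera. This applies to every conic or quadric bundle with smooth total space.
\end{cor}

\subsection{Some further questions}
Our argument needs equations for the fibers, and it is natural to ask whether this is essential.
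\begin{ques}
Does Theorem \ref{thm:B} have an analogue for every morphism of projective manifolds with rationally connected general fiber?
\end{ques}
\begin{ques}
For a quadric bundle, can the complementary summand $\Omega^Y_0$ be described in all genera in terms of the discriminant?
\end{ques}

\subsection{Structure of the paper}
Section \ref{sec:defect} contains the geometric construction and proves a quantum Lefschetz theorem over an open substack (Theorem \ref{thm:open}). We deduce Theorem \ref{thm:A} in Section \ref{sec:lef} and Theorem \ref{thm:B} in Section \ref{sec:fib}. Appendix \ref{app} proves the decomposition of CohFTs that we use as a tool. For semisimple theories it follows from \cite{Tel}, and its genus-$0$ part is the spectral decomposition of \cite{HYZZ}.

\section{Stable maps with defects}\label{sec:defect}

In this section $p:W\to X$ is a smooth morphism of smooth projective varieties, $A$ is ample on $X$, and $E\otimes p^*A$ is nef. The subvariety $\iota:Y\hookrightarrow W$ is the zero locus of a transverse section $s$ of $E$. For Theorem \ref{thm:A} we will take $X$ to be a point.

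\begin{conv}
Homology has rational coefficients, curve classes are numerical, and the usual signs for odd classes are understood. We always have $n\ge1$. We use the virtual classes of quasi-smooth derived stacks, and the compatibility of virtual pull-back with composition, base change and proper push-forward \cite{M1,Kh}.
\end{conv}

Fix a curve class $\beta$ on $X$. Write $\pi$ for a universal curve, $\varphi$ for the universal map to $W$, and $\st$ for stabilization to $\bM_{g,n}(X,\beta)$. Summing over the classes $\gamma$ on $W$ with $p_*\gamma=\beta$, put
\begin{align}
\Omega^Y_{g,n}(b_1,\dots,b_n)&=\sum_\gamma Q^\gamma\,\st_*\Big(\prod ev_i^*b_i\cap[\bM_{g,n}(Y,\gamma)]^{vir}\Big),\label{eq:defY}\\
\Omega^\lambda_{g,n}(a_1,\dots,a_n)&=\sum_\gamma Q^\gamma\,\st_*\Big(\prod ev_i^*a_i\cdot e_\lambda(R\pi_*\varphi^*E)\cap[\bM_{g,n}(W,\gamma)]^{vir}\Big).\label{eq:deftw}
\end{align}
In an insertion $b(\psi)$ at the $i$-th marking, $\psi$ always means the class $\psi_i$ of $\bM_{g,n}(X,\beta)$.

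\begin{lem}\label{lem:van}
Let $F$ be a nef vector bundle and $\xi$ a line bundle on a nodal curve $C$. If $\deg\xi|_{C'}>2p_a(C')-2$ for every connected subcurve $C'$, then $H^1(C,F\otimes\xi)=0$.
\end{lem}
\begin{proof}
Otherwise there is a nonzero map $F\otimes\xi\to\omega_C$. Let $C'$ be a connected component of its support. The map vanishes where $C'$ meets the rest of $C$. It thus gives a map $F|_{C'}\to\omega_{C'}\otimes\xi^{-1}$ which is nonzero on every irreducible component. Since $F$ is nef, $\omega_{C'}\otimes\xi^{-1}$ has nonnegative degree, a contradiction.
\end{proof}

\subsection{The construction}
Let $\cC\to B$ be a family of pointed prestable curves over a smooth algebraic stack. Let $\fP(\cC/B)$ be the stack of morphisms $\rho:C\to\cC_b$ of pointed prestable curves of the same genus which contract some rational trees and are isomorphisms elsewhere. We need two standard facts.
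\begin{enumerate}
\item $\fP(\cC/B)$ is flat over $B$.
\item If $\cC$ is glued from $\cC_1$ and $\cC_2$ along sections, then $\fP(\cC_1/B)\times_B\fP(\cC_2/B)\to\fP(\cC/B)$ is finite and preserves fundamental classes.
\end{enumerate}
For stable families these are the properties of stabilization used in \cite{Beh} to prove the splitting axiom. The general case is local on $\fP(\cC/B)$. It reduces to the stable one by adding sections of $\cC$ over which $\rho$ is an isomorphism.

A \emph{lift} is a point $\rho$ of $\fP(\cC/B)$ together with a map $\varphi:C\to W$, such that $(\rho,\varphi):C\to\cC_b\times W$ is stable and $p\varphi=u\rho$ for a map $u:\cC_b\to X$. These conditions are open on the stack of maps over $\fP(\cC/B)$. There are two basic examples.
\begin{itemize}
\item Take the universal curve over the stack $\fM_{g,n}$ of prestable curves, and require $u$ to be stable. Then $\rho\mapsto C$ is \'etale over $\fM_{g,n}$, and the lifts form $\bM_{g,n}(W,\gamma)$ with its usual virtual class.
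\item Take $(\Pp^1,0,\infty)$, and require $u$ to be constant. The lifts form a graph space $G_\gamma$ with $p_*\gamma=0$. Its markings $x_0,x_\infty$ lie over $0,\infty$.
\end{itemize}

Let $I$ be a set of markings, which we call \emph{defects}. Put
\[
\xi_I=\rho^*\sO_\cC\Big(\sum_{i\in I}x_i\Big),
\]
and let $\sigma_I$ be the pull-back of the canonical section. Define $\cN_I$ to be the derived zero locus, in the derived stack of lifts, of the section $\sigma_I\cdot\varphi^*s$ of $R\pi_*(\varphi^*E\otimes\xi_I)$. Equivalently, $\cN_I$ parametrizes sections of the derived zero locus of $\sigma_I s$ in $C\times W$. Its points are lifts that land in $Y$, except that the trees contracted to defects are free to leave $Y$. When $I=\emptyset$ we get the usual derived stack of maps to $Y$.

\begin{lem}
The morphism $\cN_I\to\fP(\cC/B)$ is quasi-smooth.
\end{lem}
\begin{proof}
The tangent complex at a point is $R\Gamma(C,[\varphi^*T_W\to\varphi^*E\otimes\xi_I])$, with the two bundles in degrees $0$ and $1$. Its $H^2$ is $H^1(C,\mathscr Q)$, where $\mathscr Q$ is the cokernel of the differential. Where $\sigma_I\ne0$ the map lands in $Y$, and the differential is surjective because $s$ is transverse.

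Let $T$ be the union of the components contracted to defects. Then $\mathscr Q\to\mathscr Q|_T$ has a kernel with finite support, so $H^1(\mathscr Q)$ is a quotient of $H^1(T,\varphi^*E)$. This vanishes by Lemma \ref{lem:van}, because $T$ is a union of rational trees in fibers of $p$.
\end{proof}

Thus $\cN_I$ has a virtual class, whether or not $R^1\pi_*(\varphi^*E\otimes\xi_I)$ vanishes.

\subsection{Trading defects for insertions}
Let $\C^*$ rotate $\Pp^1$, and let $z$ be the weight of $T_0^*\Pp^1$. On $G_\gamma$ put a defect at $0$, and linearize $\xi_0$ so that $\sigma_0$ is invariant. By Lemma \ref{lem:van},
\[
F_\gamma=R\pi_*\big(\varphi^*E\otimes\xi_0(-x_\infty)\big)
\]
is a vector bundle. Define an operator on $H^*(W)$ by
\begin{equation}\label{eq:S}
\Sh(z)a=\sum_\gamma Q^\gamma\,(ev_\infty)_*\big(ev_0^*a\cdot e_\lambda(F_\gamma)\cap[G_\gamma]^{vir}\big).
\end{equation}
Its coefficients are polynomials in $\lambda$ and $z$. The term with $\gamma=0$ is $e_{\lambda-z}(E)\,a$. This is a shift operator for the scaling action on $E$, in the sense of \cite{BMO,Ir}, and at $z=0$ it is a Seidel operator \cite{Sei}.

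\begin{prop}\label{prop:trade}
Let $a_i\in H^*(W)$. Put $a_i'=\Sh(\psi)a_i$ for $i\in I$, and $a_i'=a_i$ otherwise. Then
\begin{align}
\sum_\gamma Q^\gamma\,\st_*\Big(\prod ev_i^*a_i\cdot e_\lambda\big(R\pi_*(\varphi^*E\otimes\xi_I)\big)\cap[\bM_{g,n}(W,\gamma)]^{vir}\Big)&=\Omega^\lambda_{g,n}(a'_1,\dots,a'_n),\label{eq:tradeW}\\
\sum_\gamma Q^\gamma\,\st_*\Big(\prod ev_i^*a_i\cap[\cN_I]^{vir}\Big)&=\Omega^Y_{g,n}(\iota^*a'_1,\dots,\iota^*a'_n)\big|_{\lambda=0}.\label{eq:tradeY}
\end{align}
In \eqref{eq:tradeY}, the insertions outside $I$ may be arbitrary classes on $Y$.
\end{prop}
\begin{proof}
First consider the defect stack $G'_\gamma\subset G_\gamma$. There is a triangle
\[
F_\gamma\to R\pi_*(\varphi^*E\otimes\xi_0)\to ev_\infty^*E.
\]
It shows that $G'_\gamma$ is the derived zero locus of a section of $F_\gamma$ over the derived fiber product $G_\gamma\times_WY$. Hence
\begin{equation}\label{eq:capY}
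\sum_\gamma Q^\gamma(ev_\infty)_*\big(ev_0^*a\cap[G'_\gamma]^{vir}\big)=\iota^*\Sh(z)a\big|_{\lambda=0}.
\end{equation}

Now let $\cC$ be the universal curve over $\fM_{g,n}$. Blow up $\cC\times\mathbb A^1$ along $x_i\times\{0\}$ for $i\in I$, and mark the strict transforms of the sections. Consider the lifts of this family for which $u$ factors through the blow-down and gives a stable map. In each class $\gamma$ they form a stack that is proper over $\bM_{g,n}(X,\beta)\times\mathbb A^1$. By fact (1), the left sides of \eqref{eq:tradeW} and \eqref{eq:tradeY} can be computed over $0\in\mathbb A^1$.

Over $0$ the curve is $\cC$ with a $\Pp^1$-bundle attached at each $x_i$, $i\in I$. That bundle is associated with the rotation of $(\Pp^1,0,\infty)$. It is attached at $\infty$, it carries the defect at $0$, and $z$ becomes $\psi_i$. By fact (2), we may cut the source curves at nodes lying over the attaching points.

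The section $\sigma_I$ is invertible at these nodes. So the defect stack of the cut curve is the derived fiber product, over $Y^I$, of the stack of stable maps to $Y$ with the bundles associated with the $G'_\gamma$. Pushing forward along these bundles and using \eqref{eq:capY} gives \eqref{eq:tradeY}.

For \eqref{eq:tradeW} we glue along $W^I$ instead. The normalization sequence writes $R\pi_*(\varphi^*E\otimes\xi_I)$ in $K$-theory as $R\pi_*\varphi^*E$ on the main part plus $F_\gamma$ on each attached part.
\end{proof}

Let $U_I\subset\bM_{g,n}(X,\beta)$ be the locus of maps $u$ for which every connected subcurve $C'$ contains more than
\[
2p_a(C')-2+\deg u^*A|_{C'}
\]
markings from $I$. The condition is preserved by smoothing nodes, so $U_I$ is open.

\begin{theo}\label{thm:open}
Over $U_I$ the complex $R\pi_*(\varphi^*E\otimes\xi_I)$ is a vector bundle. In the Borel--Moore homology of $U_I$, the class $\Omega^\lambda_{g,n}(a'_1,\dots,a'_n)$ has no negative powers of $\lambda$, and it agrees at $\lambda=0$ with $\Omega^Y_{g,n}(\iota^*a'_1,\dots,\iota^*a'_n)$.
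\end{theo}
\begin{proof}
Consider a connected subcurve of the source of a lift. Either it is a rational tree contracted by $\rho$, or its image is a subcurve of at least the same genus. So Lemma \ref{lem:van} applies to the nef bundle $\varphi^*(E\otimes p^*A)$ and the line bundle $\xi_I\otimes\varphi^*p^*A^{-1}$. This proves the first claim. Over $U_I$ the stack $\cN_I$ is therefore the derived zero locus of a section of a vector bundle, and its virtual class pushes forward to the Euler class. Now compare \eqref{eq:tradeW} with \eqref{eq:tradeY}.
\end{proof}

\subsection{Spreading the markings}
We next show that restricting to $U_I$ loses nothing, once enough markings are added. The following lemma is the elementary cohomological counterpart of the nilpotence theorem of Voevodsky and Voisin (see \cite{Voe}).

\begin{lem}\label{lem:nil}
Let $Z\to B$ be a proper morphism of separated Deligne--Mumford stacks of finite type. A product of more than $2\dim B$ classes in $H^*(Z)$, each of which vanishes on every fiber, is zero.
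\end{lem}
\begin{proof}
By proper base change, each class lies in the first step of the Leray filtration. That filtration is multiplicative and vanishes beyond step $2\dim B$.
\end{proof}

Write $\bM_n=\bM_{g,n}(X,\beta)$. On its universal curve $\cC=\bM_{n+1}$ put
\[
\cL=(\omega_{\log}\otimes u^*A^3)^{\otimes(2g+1+A\cdot\beta)}.
\]
This has degree greater than $2g+A\cdot\beta$ on every component of every fiber. Let $k$ be its total degree on a fiber.

On $\bM_{n+k}$, let $\ell_i$ be the pull-back of $c_1(\cL)$ by the $i$-th new point. For $j<i$, let $s_{ij}$ be the pull-back of the divisor class of the section $x_{n+j}$ of $\bM_{n+i}\to\bM_{n+i-1}$. For $N=km$, divide the $N$ new markings of $\bM_{n+N}$ into $m$ groups of size $k$. Let $pr_a:\bM_{n+N}\to\bM_{n+k}$ remember the $a$-th group. Define
\begin{equation}\label{eq:theta}
\theta_0=\prod_{i=1}^k\Big(\ell_i-\sum_{j<i}s_{ij}\Big),\qquad \theta=\prod_{a=1}^m pr_a^*\theta_0 .
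\end{equation}

\begin{lem}\label{lem:theta}
The class $\theta$ has degree $(k!)^m$ on the fibers of $\ft:\bM_{n+N}\to\bM_n$. Let $I$ be the set of new markings. For $m$ large, $\theta$ restricts to zero in the cohomology of every irreducible closed substack of $\bM_{n+N}\setminus U_I$.
\end{lem}
\begin{proof}
Consider the fiber of $\bM_{n+k}$ over a point $b\in\bM_n$. Configurations of distinct non-special points of $\cC_b$ are dense in it. Its irreducible components are therefore indexed by sequences $(\Gamma_1,\dots,\Gamma_k)$ of components of $\cC_b$. Integrating one point at a time, the degree of $\theta_0$ on such a component is
\[
\prod_i\big(\deg\cL|_{\Gamma_i}-\#\{j<i:\Gamma_j=\Gamma_i\}\big).
\]
In the same way its total degree is $k!$. This gives the first claim.

Call a group \emph{balanced} if its points are distinct and non-special on $\cC_b$, with exactly $\deg\cL|_\Gamma$ of them on each component $\Gamma$. This is an open condition. By the displayed formula, $\theta_0$ has degree zero on every $k$-dimensional component of a fiber of the unbalanced locus. Since $\theta_0\in H^{2k}$, it vanishes on these fibers.

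Say that two groups $a,a'$ \emph{collide} if they have a point of $\cC_b$ in common. The collision locus in $\bM_{n+k}\times_{\bM_n}\bM_{n+k}$ is closed, and its fibers have dimension less than $2k$. So $pr_a^*\theta_0\cdot pr_{a'}^*\theta_0$ vanishes on them.

Let $Z\subset\bM_{n+N}$ be irreducible and closed, with $\theta|_Z\ne0$. Put $D=2\dim\bM_n$. By Lemma \ref{lem:nil}, at the generic point of $Z$ at most $D$ groups are unbalanced, and a maximal set of disjoint colliding pairs has at most $D$ members. Every other colliding group meets one of the at most $2Dk$ points of these pairs. By maximality, no two such groups meet the same point.

Hence for $m>(2k+3)D$ some group is balanced and collides with no other. The strict transform of each component of $\cC_b$ then carries more than $2g+A\cdot\beta$ markings from $I$. A connected subcurve containing no such strict transform is a rational tree contracted in $X$. Thus $Z$ meets $U_I$.
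\end{proof}

\begin{cor}\label{cor:inj}
If $X$ is a point and $m$ is large, then $\ft^*:H^*(\bM_{g,n})\to H^*(U_I)$ is injective.
\end{cor}
\begin{proof}
Suppose $\ft^*\alpha$ vanishes on $U_I$. By \cite[Corollaire 8.2.8]{Del}, it is a sum of Gysin images from resolutions of the components of the complement. So $\theta\cdot\ft^*\alpha=0$, and pushing forward gives $(k!)^m\alpha=0$.
\end{proof}

\section{Quantum Lefschetz in all genera}\label{sec:lef}

In this section $X$ is a point.

\subsection{The quantum Euler class}
Let $*^\lambda_\tau$ be the big quantum product of $\Omega^\lambda$, with $\tau\in H^*(W)$ formal. It is defined by the Euler classes of the genus-$0$ bundles $\pi_*(\varphi^*E(-x))$, where $x$ is the output marking. So it is regular in $\lambda$. The maps to $Y$ are cut out over $ev_x^{-1}(Y)$ by a section of this bundle. This gives the genus-$0$ Lefschetz theorem \cite{KKP} in the form
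\begin{equation}\label{eq:hom}
\iota^*(a*^0_\tau b)=\iota^*a*_{\iota^*\tau}\iota^*b.
\end{equation}

Put $\nabla^\lambda_b=z\partial_b-b*^\lambda_\tau$. Define $\Sh_\tau(z)$ as in \eqref{eq:S}, summing over any number $l$ of further unconstrained markings, with insertion $\tau$ and weight $1/l!$. It has the usual property of a shift operator.

\begin{lem}\label{lem:shift}
$\nabla^\lambda_b\circ\Sh_\tau=\Sh_\tau\circ\nabla^{\lambda-z}_b$.
\end{lem}
\begin{proof}
The derivative $\partial_b$ adds a marking $y$ with insertion $b$. Pull back the relation $[0]-[\infty]=-z$ in $H^*_{\C^*}(\Pp^1)$ by $\rho(y)$. The two divisors become the sums of the boundary divisors on which $y$ lies on a contracted tail with $x_0$, respectively $x_\infty$. On these tails $\xi_0$ is trivial, with weight $-z$, respectively $0$. Splitting off the tails gives
\[
-z\,\partial_b\Sh_\tau=\Sh_\tau\circ(b*_\tau^{\lambda-z})-(b*^\lambda_\tau)\circ\Sh_\tau.\qedhere
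\]
\end{proof}

Define $\qe=\Sh(0)1$. Setting $z=\tau=0$ in the lemma shows that $\Sh(0)$ is quantum multiplication by $\qe$. The next lemma is a form of genus-$0$ quantum Serre duality; compare \cite{IMM}.

\begin{lem}\label{lem:T}
There is an operator $T_\lambda=1+O(Q)$ on $H^*(W)$, with coefficients polynomial in $\lambda$, such that
\[
\qe*a=T_\lambda\big(e_\lambda(E)\,a\big),\qquad
(\iota^*\qe|_{\lambda=0})*b=\iota^*T_0\,\iota_*b
\]
for all $a\in H^*(W)$ and $b\in H^*(Y)$.
\end{lem}
\begin{proof}
On $\bM_{0,3}(W,\gamma)$ take $I=\{3\}$. A connected subcurve containing both $x_1$ and $x_2$ contains the component not contracted by $\rho$, on which $\xi_I$ has degree $1$. By Lemma \ref{lem:van},
\[
F'_\gamma=R\pi_*\big(\varphi^*E\otimes\xi_I(-x_1-x_2)\big)
\]
is a vector bundle, and $F'_0=0$. Put
\[
T_\lambda a=\sum_\gamma Q^\gamma(ev_2)_*\big(ev_1^*a\cdot e_\lambda(F'_\gamma)\cap[\bM_{0,3}(W,\gamma)]^{vir}\big).
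\]
The bundle $R\pi_*(\varphi^*E\otimes\xi_I)$ is an extension of $ev_1^*E\oplus ev_2^*E$ by $F'_\gamma$. So \eqref{eq:tradeW} with $a_3=1$ gives the first formula. Likewise $\cN_I$ is the derived zero locus of a section of $F'_\gamma$ over the derived preimage of $Y\times Y$. So \eqref{eq:tradeY} gives
\[
\int_Y\big((\iota^*\qe|_{\lambda=0})*b\big)\,b'=\int_W(T_0\iota_*b)\,\iota_*b'
\]
for all $b'\in H^*(Y)$, which is the second formula.
\end{proof}

\begin{cor}\label{cor:sector}
The element $\qe$ is invertible on $H_+$ and nilpotent on $H_0/\lambda H_0$. The map $\iota^*$ is an isometric ring isomorphism from $H_+/\lambda H_+$ to the factor $H_+^Y$ on which $\iota^*\qe|_{\lambda=0}$ is invertible.
\end{cor}
\begin{proof}
Set $\lambda=0$. Since $T_0$ is invertible, the kernel of $\qe*$ is the annihilator of $e(E)$ under cup product, which is the radical of $\eta_0$. On each local factor $\qe$ is either invertible or nilpotent. This gives the first claim.

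Next put $J=T_0\iota_*$. Then $J\iota^*=\qe*$ and $\iota^*J=(\iota^*\qe)*$. So $\iota^*$ is bijective between the summands on which these two operators are invertible. It preserves products by \eqref{eq:hom}, and pairings by the projection formula.
\end{proof}

\begin{lem}
For fixed $g$ and $n$, the order of the pole of $\Omega^\lambda_{g,n}$ at $\lambda=0$ is bounded independently of $\gamma$. Thus $\Omega^\lambda$ is a CohFT over $\K((\lambda))$.
\end{lem}
\begin{proof}
Take $N$ and $I$ as in Corollary \ref{cor:inj}. By Lemma \ref{lem:T}, $\Sh(0)^{-1}$ has a pole of finite order. So does $\Sh(\psi)^{-1}$, because $\psi$ is nilpotent on $\bM_{g,n+N}$. Theorem \ref{thm:open} now bounds the pole of
\[
\ft^*\Omega^\lambda_{g,n}(a_1,\dots,a_n)=\Omega^\lambda_{g,n+N}(a_1,\dots,a_n,1,\dots,1)
\]
on $U_I$. Apply Corollary \ref{cor:inj}.
\end{proof}

\subsection{Completing the proof of Theorem \ref{thm:A}}
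Corollary \ref{cor:sector} is the first assertion of the theorem. Apply Appendix \ref{app} to $(\Omega^\lambda,H_+)$ and to $(\Omega^Y,H^Y_+)$. We get projectors $P$ and $\Pi$, matrices $R$, edge terms $\mathcal V$ and vacuum vectors $\nu$, which we distinguish by superscripts. Say that an object of the twisted theory \emph{specializes} to one for $Y$ if it is regular at $\lambda=0$ and $\iota^*$ carries its value there to the latter.

\smallskip
\emph{Step 1: the legs.} The projector $\Pi^\lambda$ is regular in $\lambda$ by Lemma \ref{lem:proj}(1). Apply Lemma \ref{lem:proj}(2) to Lemma \ref{lem:shift} and to \eqref{eq:hom}, differentiating along the idempotent of $H_+$. At $\tau=0$ this gives
\[
\Pi^\lambda\,\Sh=\Sh\,\Pi^{\lambda-z},\qquad \Pi^Y\iota^*=\iota^*\,\Pi^\lambda|_{\lambda=0}.
\]
By \eqref{eq:R}, it follows that $R^\lambda$ and $\nu^\lambda$ specialize to $R^Y$ and $\nu^Y$.

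Moreover $\Sh$ maps $\operatorname{Im}\Pi^{\lambda-z}$ to $\operatorname{Im}\Pi^\lambda$. Modulo $z$ this map is multiplication by $\qe$ on $H_+$, so it is an isomorphism. Therefore
\begin{equation}\label{eq:image}
R^\lambda(z)H_+\subset\operatorname{Im}\Pi^\lambda(z)\subset\Sh(z)H[[z]].
\end{equation}

\emph{Step 2: the edges.} The tensor $\eta_\lambda^{-1}$ has poles. However,
\[
(\Pi^\lambda(z)\otimes1)\,\eta_\lambda^{-1}=(\Pi^\lambda(z)\otimes\Pi^\lambda(-z))\,\eta_\lambda^{-1}
\]
is the inverse of the pairing between $\operatorname{Im}\Pi^\lambda(z)$ and $\operatorname{Im}\Pi^\lambda(-z)$. By Corollary \ref{cor:sector}, this pairing is perfect over $\K[[\lambda,z]]$, and at $\lambda=0$ the map $\iota^*$ identifies it with the corresponding pairing for $Y$. So the displayed tensor specializes to $(\Pi^Y(z)\otimes1)\eta_Y^{-1}$. Setting $z=0$ gives the same statement for $P$.

By \eqref{eq:R}, $R-1$ is a $z$-adic limit of linear combinations of nonempty words in $P$ and $\Pi$. The numerator of the edge term $\mathcal V(z,w)$ is
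\[
-\big((R(z)-1)\otimes R(w)+1\otimes(R(w)-1)\big)\,\eta^{-1}.
\]
Hence $\mathcal V^\lambda$ specializes to $\mathcal V^Y$.

\smallskip
\emph{Step 3: the vertices.} Take $N$ and $I$ as in Corollary \ref{cor:inj}. Consider the graph sum for $(\Omega^\lambda_+)_{g,n+N}$ with all inputs in $H_+$, and restrict it to $U_I$.

For a vertex $v$ of a stable graph, let $I_v$ be the set of legs from $I$ at $v$. The preimage of $U_I$ under the gluing map lies in $\prod_vU_{I_v}$. Indeed, gluing cannot lower the genus of a connected subcurve, and it does not change its markings from $I$.

By \eqref{eq:image}, the insertions at the legs in $I_v$ have the form $\Sh(\psi)a(\psi)$ with $a$ regular. By Steps 1 and 2, all other insertions are regular and specialize correctly. So Theorem \ref{thm:open} applies at each vertex. Gysin maps commute with restriction to open sets. We conclude that $(\Omega^\lambda_+)_{g,n+N}$ specializes to $(\Omega^Y_+)_{g,n+N}$ on $U_I$.

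\smallskip
\emph{Step 4: forgetting the defects.} Apply the vacuum identity \eqref{eq:vac} $N$ times, and discard the mixed terms by Proposition \ref{prop:split}. This writes $\ft^*(\Omega_+)_{g,n}(a_1,\dots,a_n)$ as a finite sum of classes
\[
\alpha\cdot(\Omega_+)_{g,n+N}(a_1,\dots,a_n,w_1,\dots,w_N).
\]
Here the $w_i$ are coefficients of $P\nu(z)$, and $\alpha$ is a product of pull-backs of cotangent classes. The formula is the same for the two theories.

By Step 3, $\ft^*(\Omega^\lambda_+)_{g,n}$ specializes to $\ft^*(\Omega^Y_+)_{g,n}$ on $U_I$. Apply Corollary \ref{cor:inj} to the coefficient of each nonpositive power of $\lambda$. This proves Theorem \ref{thm:A}. Under the hypothesis of Corollary \ref{cor:all} we have $P^Y=\Pi^Y=R^Y=1$, so that corollary follows too. \qed

\begin{rmk}\label{rmk:pbdl}
Corollary \ref{cor:all} covers every projective bundle over every smooth projective base $B$. After a twist, $V$ is a subbundle of a trivial bundle $\sO^l$. Then $\Pp(V)\subset B\times\Pp^{l-1}$ is cut out by a section of the globally generated bundle $\sO(1)\otimes(\sO^l/V)$. To see that $\det(\iota^*\qe\,*)\neq0$ at $\lambda=0$, discard the curves that are not contracted in $B$ and reduce modulo $H^{>0}(B)$. This leaves the case of a linear subspace of $\Pp^{l-1}$, which follows from Lemma \ref{lem:fiber} below.
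\end{rmk}

\section{Fibrations in Fano complete intersections}\label{sec:fib}

We now take $W=\Pp(V)$ and $E$ as in \eqref{eq:ci}. Since $E\otimes p^*A$ is globally generated for $A$ sufficiently ample, Section \ref{sec:defect} applies.

The class in Theorem \ref{thm:B} is $\qe(z)=\Sh(z)1|_{\lambda=0}$, restricted to $Y$. The spaces $G_\gamma$ and the bundles $F_\gamma$ are associated with $V$ and the $M_j$, so the coefficients of $\qe(z)$ are universal. The coefficient of $q^l$ has complex degree $\operatorname{rank}E-l(r-d)$. Hence $\qe(z)$ is a polynomial, and for hypersurfaces it has the form stated in the introduction.

\subsection{Counting over a fixed curve}
In this subsection $\K=\Q((q))$, and $H$, $H_+$, $\qe$ refer to a fiber $\Pp^{r-1}$ twisted by the restriction of $E$.

\begin{lem}\label{lem:fiber}
The algebra $H_+/\lambda H_+$ has a factor which is a field of degree $r-d$ over $\K$.
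\end{lem}
\begin{proof}
Write the restriction of $E$ as $\bigoplus_{i=1}^b\sO(l_i)$ and put $\kappa=\prod l_i^{l_i}$. Put $x=h$ if $d\le r-2$, and $x=h+q\prod l_i!$ if $d=r-1$. By Givental's mirror theorem \cite{G1}, the twisted ring at $\lambda=0$ and its quotient by the radical of $\eta_0$ are
\[
\K[x]/(x^r-\kappa qx^d)\qquad\text{and}\qquad\K[x]/(x^{r-b}-\kappa qx^{d-b}).
\]
So the factor $\K[x]/(x^{r-d}-\kappa q)$ does not meet the radical.
\end{proof}

Let $C$ be a pointed nodal curve of genus $g$, with bundles $V',M'_j$ of the same ranks as $V,M_j$. Form $E'$ on $\Pp(V')$ as in \eqref{eq:ci}. Let $S_l$ be the stack of stable sections of $\Pp(V')\to C$ of $h$-degree $l$, with markings over those of $C$. For $a\in H^*(\Pp^{r-1})$ put
\[
Z(a)=\sum_lq^l\int_{[S_l]^{vir}}ev_1^*a\cdot e_\lambda(R\pi_*\varphi^*E')\in\Q[\lambda^{\pm1}]((q)).
\]
These series are deformation invariant. They split at nodes with the pairing $\eta_\lambda$, and markings with insertion $1$ may be forgotten.

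The stack of curves with bundles of fixed ranks and degrees is smooth and connected. So $Z$ depends only on $g$ and $\bd=(\deg V',\deg M'_1,\dots,\deg M'_t)$, and we write $Z_{g,\bd}$. Put $\bd_0=(0,\operatorname{rank}M_1,\dots,\operatorname{rank}M_t)$.

\begin{lem}\label{lem:nonzero}
Fix $g$ and $\bd$. For every sufficiently large $N$ there is a $j$ such that $Z_{g,\bd+N\bd_0}(h^j)$ is regular and nonzero at $\lambda=0$.
\end{lem}
\begin{proof}
Define $\Phi(\bd)$ by $\eta_\lambda(\Phi(\bd),a)=Z_{0,\bd}(a)$. Let $\Delta$ be the image of $\eta_\lambda^{-1}$ under the quantum product. Degenerate so that the bundles are trivial except on rational tails. This gives
\[
\Phi(0)=1,\qquad\Phi(\bd+\bd')=\Phi(\bd)*\Phi(\bd'),\qquad Z_{g,\bd}(a)=\eta_\lambda(\Delta^{*g}*\Phi(\bd),a).
\]
By \eqref{eq:S} we have $\Phi(\bd_0)=\qe$.

If $C=\Pp^1$ and $E'$ is nef, then $\Phi$ is the push-forward of the Euler classes of the bundles $\pi_*(\varphi^*E'(-x_1))$. It is then regular in $\lambda$. So both $\qe^{*N}*\Phi(\bd)$ and $\qe^{*N}*\Phi(\bd)^{-1}$ are regular for large $N$.

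By Corollary \ref{cor:sector}, the $H_+$-component of $\Phi(\bd+N\bd_0)$ is thus a unit of $H_+$, while the $H_0$-component tends to zero $\lambda$-adically as $N\to\infty$. The element $\Delta$ has a pole of finite order. Its $H_+$-component is regular, and is invertible on the separable field factor of Lemma \ref{lem:fiber}. So for large $N$ the element $\Delta^{*g}*\Phi(\bd+N\bd_0)$ is regular, and its value at $\lambda=0$ is a nonzero element of $H_+/\lambda H_+$. Such an element pairs nontrivially with some $h^j$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:B}}
Let $\bd$ be the list of the degrees of $V$ and the $M_j$ on $\beta$. Choose $N=km$ large enough for Lemmas \ref{lem:theta} and \ref{lem:nonzero}, and let $I$ be the set of new markings. Choose $j$ and $l$ so that the coefficient $c_0$ of $q^l$ in $Z_{g,\bd+N\bd_0}(h^j)|_{\lambda=0}$ is nonzero. Let $\gamma$ be the class over $\beta$ with $h\cdot\gamma=l$.

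Because $p$ is smooth, $\st:\bM_{g,n+N}(W,\gamma)\to\bM_{g,n+N}(X,\beta)$ is a quasi-smooth morphism followed by a base change of the flat morphism $\fP\to\fM_{g,n+N}$. So it has a virtual pull-back $\st^!$, which takes virtual class to virtual class. Over $U_I$, Theorem \ref{thm:open} lets us define the operational Chow class
\[
\alpha\longmapsto\st_*\Big(ev_1^*h^j\cdot e\big(R\pi_*(\varphi^*E\otimes\xi_I)\big)\cap\st^!\alpha\Big).
\]

Its value on a point $u:C\to X$ is a count over the fixed curve $C$, with $V'=u^*V$ and with each $u^*M_i$ twisted by the $N$ defects. This value is $c_0$. Since $c_0\neq0$, the operational class has degree zero. As in \cite{M2}, a class of degree zero is multiplication by a locally constant function, here the constant $c_0$. It follows that the Chow class
\[
\st_*\big(ev_1^*h^j\cap[\cN_I]^{vir}\big)-c_0\,[\bM_{g,n+N}(X,\beta)]^{vir}
\]
vanishes on $U_I$.

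This class is therefore a combination of irreducible cycles in the complement of $U_I$. By Lemma \ref{lem:theta}, its cap product with $\theta$ vanishes in homology. The virtual class of $\bM_{g,n+N}(X,\beta)$ is the flat pull-back of that of $\bM_{g,n}(X,\beta)$. Pushing forward by $\ft$, we obtain
\[
\ft_*\Big(\theta\cap\st_*\big(ev_1^*h^j\cap[\cN_I]^{vir}\big)\Big)=c_0\,(k!)^m\,[\bM_{g,n}(X,\beta)]^{vir}.
\]
Substituting \eqref{eq:tradeY} on the left proves the theorem, with $c=c_0(k!)^m$. \qed

\appendix
\section{Splitting a cohomological field theory}\label{app}

Let $\Omega$ be a CohFT with unit on $(H,\eta)$, over a field of characteristic zero. Let $\varepsilon$ be an even idempotent of its quantum product. Put $P=\varepsilon*$, $H_+=PH$ and $H_0=(1-P)H$. Let $\varepsilon_\tau$ be the unique lift of $\varepsilon$ to an idempotent of the formal big product $*_\tau$. Put $\nabla_b=z\partial_b-b*_\tau$. All operators below are power series in $\tau$ and $z$.

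\begin{lem}\label{lem:proj}
\leavevmode
\begin{enumerate}
\item There is a projector $\Pi(\tau,z)=\varepsilon_\tau*_\tau+O(z)$ that commutes with $\nabla$. It is defined over any $\Q$-algebra over which $*_\tau$ and $\varepsilon$ are defined.
\item Let $\partial$ be a vector field in $\tau$. Suppose that projectors $\Pi$ and $\Pi'$ commute with $z\partial-B$ and $z\partial-B'$ respectively, and that $\Pi\equiv B$ and $\Pi'\equiv B'$ modulo $z$. If $(z\partial-B')\Psi=\Psi(z\partial-B)$, then $\Pi'\Psi=\Psi\Pi$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Choose a frame in which $\varepsilon_\tau*_\tau$ is the constant matrix $P$. The operator $[P,-]$ is invertible on off-diagonal blocks. So successive gauge transformations $1+z^kB_k$ make $\nabla_{\varepsilon_\tau}$ block diagonal. Among the off-diagonal terms of all the $\nabla_b$, take one of lowest order in $z$. By flatness it commutes with $P$, so it is zero. Thus $P$ is flat in the new frame.

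(2) The operator $\Theta=\Pi'\Psi(1-\Pi)$ also intertwines the connections. Its lowest coefficient in $z$, say $\Theta_k$, satisfies $B'|_{z=0}\Theta_k=\Theta_kB|_{z=0}$. The left side is $\Theta_k$ and the right side is $0$. So $\Theta=0$. In the same way $(1-\Pi')\Psi\Pi=0$.
\end{proof}

Part (2) shows that $\Pi$ is unique, and hence $\Pi(\tau,-z)^*=\Pi(\tau,z)$. Write $\Pi=\Pi(0,z)$. Following \cite[I.4.6]{Kato}, put
\begin{equation}\label{eq:R}
R(z)=\big(\Pi P+(1-\Pi)(1-P)\big)\big(1-(\Pi-P)^2\big)^{-1/2}.
\end{equation}
Then $R(0)=1$, $R(-z)^*R(z)=1$ and $RP=\Pi R$.

Let $\Omega'=R^{-1}\Omega$ for the group action of \cite[Section 2]{PPZ}, without translation. Thus $\Omega'$ is the sum over stable graphs with $\Omega$ at the vertices, $R(\psi)$ at the legs, and
\[
\mathcal V(z,w)=\frac{\eta^{-1}-(R(z)\otimes R(w))\eta^{-1}}{z+w}
\]
at the edges. It is a CohFT, and $\Omega=R\Omega'$. In place of a unit it has the \emph{vacuum} $\nu(z)=R(z)^{-1}1$:
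\begin{equation}\label{eq:vac}
\Omega'_{g,n+1}(a_1,\dots,a_n,\nu(\psi))=\ft^*\Omega'_{g,n}(a_1,\dots,a_n).
\end{equation}
To check this, note that the last leg now carries the unit of $\Omega$, and compare each $\psi$-class with its pull-back. At a leg the difference contributes $(R(z)-1)/z$. This is cancelled by the graph in which that leg and the last one lie on a trivalent rational vertex. At an edge, viewing $\mathcal V$ as an operator, the cancellation is
\[
\frac{\mathcal V(z,w)-\mathcal V(0,w)}z+\frac{\mathcal V(z,w)-\mathcal V(z,0)}w+\mathcal V(z,0)\mathcal V(0,w)=0.
\]

\begin{prop}\label{prop:split}
If $a_1\in H_+$ and $a_2\in H_0$, then $\Omega'_{g,n}(a_1,\dots,a_n)=0$. Hence the restrictions $\Omega_+$ and $\Omega_0$ of $\Omega'$ to $H_+$ and $H_0$ are CohFTs, and $\Omega=R(\Omega_+\oplus\Omega_0)$.
\end{prop}
\begin{proof}
\emph{Genus $0$.} We use Givental's formalism \cite{G2}. The genus-$0$ potential of $\Omega$, with $\psi$-insertions, defines a formal Lagrangian $L\subset H((z))$. The sum over trees says that the Lagrangian of $\Omega'$ is $R^{-1}L$. The tangent spaces of $L$ have the form $M_\tau H[[z]]$, where $M_0=1$ and $M_\tau\circ\nabla_b=z\partial_b\circ M_\tau$.

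By flatness, $M_\tau\Pi(\tau,z)M_\tau^{-1}=\Pi$. So $\Pi$ preserves every tangent space of $L$, and $P$ preserves every tangent space of $R^{-1}L$. The Hessian of the potential of $\Omega'$ is therefore block diagonal, which means that all mixed genus-$0$ integrals vanish. Since the strata span $H_*(\bM_{0,n})$, the splitting axiom shows that the mixed classes vanish too.

\smallskip
\emph{Genus $g\geq1$.} We use induction on $g$. Let $D_J$ be the boundary divisor with a rational tail carrying the markings $J$. On $\bM_{g,n+1}$ put
\[
\delta=\sum_{J\supset\{1,n+1\}}D_J-\sum_{J\supset\{2,n+1\}}D_J .
\]
We claim that
\begin{equation}\label{eq:delta}
\ft_*\big(\delta\cdot\Omega'_{g,n+1}(a_1,\dots,a_n,P\nu(\psi))\big)=\Omega'_{g,n}(a_1,\dots,a_n).
\end{equation}
The second sum in $\delta$ contributes zero, because its tails have mixed inputs. In the first sum the tail carries $a_1\in H_+$, so we may replace $P\nu$ by $\nu$. If $|J|\ge3$, then \eqref{eq:vac} shows that the class on $D_J$ is a pull-back along the forgetful map, and it pushes forward to zero. The divisor $D_{\{1,n+1\}}$ gives the right side.

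Iterating \eqref{eq:delta} $k$ times writes $\Omega'_{g,n}(a_1,\dots,a_n)$ as a sum of push-forwards of multiples of classes
\begin{equation}\label{eq:last}
\delta_1\cdots\delta_k\cdot\Omega'_{g,n+k}(a_1,\dots,a_n,w_1,\dots,w_k),
\end{equation}
where $\delta_i$ is the pull-back of $\delta$ from $\bM_{g,n+i}$.

Let $\mathcal M^{rt}$ denote the locus of curves with a smooth component of genus $g$. Over $\mathcal M^{rt}_{g,2}$ these components form a smooth family $\cC$ with two sections $x_1,x_2$. On $\mathcal M^{rt}_{g,n+k}$, the class $\delta_i$ is the pull-back of $[x_1]-[x_2]\in H^2(\cC)$ by the $(n+i)$-th point. This class vanishes on the fibers of $\cC$. By Lemma \ref{lem:nil}, $\delta_1\cdots\delta_k$ vanishes on $\mathcal M^{rt}_{g,n+k}$ for large $k$.

By \cite[Corollaire 8.2.8]{Del}, the product is then a sum of Gysin images under gluing maps all of whose factors have genus less than $g$. Since $H_+\perp H_0$, the splitting axiom and the induction hypothesis show that the mixed class in \eqref{eq:last} pulls back to zero under each of these maps. So \eqref{eq:last} vanishes.
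\end{proof}

\end{document}
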